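\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\zo}{\{0,1\}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\Forr}{\mathrm{Forr}}
\newcommand{\cert}{\mathrm{cert}}
\newcommand{\ket}[1]{|#1\rangle}

\title{The Limits of Quantum-Classical Equivalence\\ for Composed Communication Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\epsilon>0$, we construct a total function $f(x\oplus y)$ on $N$ bits with quantum communication complexity $O(\log N)$ and randomized complexity $\Omega(N^{1-\epsilon})$. Quantum-classical equivalence therefore fails for XOR functions. The quantum cost is optimal for such a classical bound; earlier separations for total functions gave a polylogarithmic cost. We use this function to determine all gadgets $g$ for which $f\circ g$ has polynomially related quantum and classical complexities for every total $f$. Apart from trivial gadgets, they are exactly those that contain both AND and OR, the condition that Sherstov proved sufficient. Every other gadget admits a gap of the largest possible order, $R=2^{\Omega(Q)}$. In particular, the conjectured equivalence for $f(x\wedge y)$ is false, even for monotone $f$. If factors polylogarithmic in the number of variables are allowed, XOR is the only gadget for which equivalence fails.
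\end{abstract}

\section{Introduction}

In a communication problem $F\colon X\times Y\to\zo$, Alice holds $x$, Bob holds $y$, and they wish to determine $F(x,y)$. We write $R(F)$ for the number of classical bits that they need to exchange when they share random coins and may err with probability $1/3$. The number of qubits needed is $Q^*(F)$ with prior entanglement, and $Q(F)$ with neither entanglement nor shared coins. Every problem obeys
\begin{equation}\label{eq:max}
R(F)\le 2^{O(Q^*(F)+1)};
\end{equation}
see~\cite{SZ08}. It was long conjectured that $R(F)$ is polynomial in $Q^*(F)$ whenever $F$ is total~\cite{SZ09}.

Much of the work on this conjecture concerns \emph{composed} problems
\[
(f\circ g)(x,y)=f\bigl(g(x_1,y_1),\dots,g(x_n,y_n)\bigr),
\]
where $f\colon\zo^n\to\zo$ is arbitrary and $g$ is a fixed \emph{gadget}. Several authors~\cite{BdW01,SZ09} proposed proving it for $f(x\wedge y)$, and Razborov~\cite{Raz03} did so for symmetric $f$. Sherstov~\cite{She10} proved equivalence for all $f$ when the task is to compute both $f(x\wedge y)$ and $f(x\vee y)$, and also for $f\circ g$ when $g$ contains both AND and OR as submatrices. He described the gadgets that his theorem leaves out. Among them are AND, XOR and equality.

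There has been rapid progress in the past year. Bhattacharya, Byramji, Chattopadhyay, Dahiya and Lovett~\cite{BBCDL26} proved equivalence for every $f(x\wedge y)$ up to factors polylogarithmic in $n$, building on a similar result for an equality gadget~\cite{CDL26}. They named XOR functions $f(x\oplus y)$ as the next case to settle. For those, equivalence was known for special classes of $f$~\cite{ZS09,MO09}. Gavinsky~\cite{Gav26} then refuted the general conjecture with a total function of polylogarithmic quantum and polynomial randomized complexity. Le~Gall~\cite{LG26} raised the randomized bound to $\Omega(N^{1-\epsilon})$ on inputs of length $N$, again with polylogarithmic quantum cost.

Three questions remain. Does equivalence hold for XOR functions? Can the dependence on $n$ be removed for AND and the other gadgets outside Sherstov's class? Can a total function attain the bound~\eqref{eq:max}? A polylogarithmic quantum cost yields only $R\ge 2^{Q^{\Omega(1)}}$.

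\subsection{Our Results}

We answer all three questions. For a total or partial function $f$ on $\zo^N$, put $f^\oplus(x,y)=f(x\oplus y)$.

\begin{theorem}[XOR functions]\label{thm:xor}
Fix $\epsilon>0$. For every $N$ there is a total function $\varphi\colon\zo^N\to\zo$ with
\[
Q(\varphi^\oplus)=O(\log N),\qquad R(\varphi^\oplus)=\Omega(N^{1-\epsilon}).
\]
The quantum protocol uses a constant number of messages.
\end{theorem}

Thus $R(\varphi^\oplus)=2^{\Omega(Q(\varphi^\oplus))}$, which meets~\eqref{eq:max} up to the constant in the exponent. The parameters are those obtained for \emph{partial} functions by Bansal and Sinha~\cite{BS21} and by Sherstov, Storozhenko and Wu~\cite{SSW21}.

Our second result settles the conjecture on $f(x\wedge y)$ in the form in which it was posed.

\begin{theorem}[AND functions]\label{thm:and}
Fix $\epsilon>0$. For every $n$ there is a monotone function $f\colon\zo^n\to\zo$ with
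\[
Q(f\circ\AND)=O(\log\log n),\qquad R(f\circ\AND)=\Omega(\log^{1-\epsilon}n).
\]
\end{theorem}

This is consistent with the bound $O(Q^*(f\circ\AND)^7\log^2n)$ of~\cite{BBCDL26}. It shows that the exponent of $\log n$ in any bound of that form is at least~$1$.

Finally, we classify all gadgets. Call $g$ \emph{trivial} if it is a function of only one of its two arguments, in which case $f\circ g$ needs at most one bit of communication. Say that $g$ \emph{contains} $\AND$ if some $2\times2$ submatrix has exactly one $1$, and that it \emph{contains} $\OR$ if some $2\times 2$ submatrix has exactly one $0$.

\begin{theorem}[Classification of gadgets]\label{thm:class}
Fix a nontrivial gadget $g$ on a finite domain and a constant $\epsilon>0$. Let $f$ range over total Boolean functions on $n\ge 4$ variables.
\begin{enumerate}
\item[(i)] If $g$ contains both $\AND$ and $\OR$, then $R(f\circ g)\le (Q^*(f\circ g)+2)^{O(1)}$ for all $f$.
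\item[(ii)] If $g$ contains exactly one of them, then $R(f\circ g)\le (Q^*(f\circ g)+\log n)^{O(1)}$ for all $f$. However, some monotone $f$ has $Q^*(f\circ g)=O(\log\log n)$ and $R(f\circ g)=\Omega(\log^{1-\epsilon}n)$.
\item[(iii)] If $g$ contains neither, then some $f$ has $Q(f\circ g)=O(\log n)$ and $R(f\circ g)=\Omega(n^{1-\epsilon})$.
\end{enumerate}
\end{theorem}

Part~(i) is Sherstov's theorem, and the upper bound in~(ii) follows quickly from~\cite{BBCDL26,KLMY21}. The separations in~(ii) and~(iii) are new. They show that Sherstov's condition is necessary, and that no gadget has intermediate behavior: the worst-case gap is either polynomial or $2^{\Theta(Q^*)}$.

\subsection{Our Techniques}

The proof of Theorem~\ref{thm:xor} follows the framework of Gavinsky~\cite{Gav26} in the form given by Le~Gall~\cite{LG26}. The answers to several instances of a hard partial function spell out an \emph{address}. The cell at that address is meant to hold a certificate that the instances satisfy their promise and have those answers. This is the cheat sheet construction of~\cite{ABK16}, adapted to communication in~\cite{ABB16}. The certificate is a fully linear proof~\cite{BBCGI19}, which players holding additive shares can check cheaply. As in~\cite{LG26}, we keep the input short by means of a linear extractor. None of these devices is ours. We add three steps.

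First, we share the \emph{whole} input additively, including the hard instances. The quantum protocol and the certificate test both survive this change, and the result is an XOR function.

Second, we reduce the cost of finding the address. The address has $\Theta(\log N)$ bits and one instance costs $\Theta(\log N)$ qubits, so solving one instance per bit would cost $\Theta(\log^2N)$. Instead, we cut the address into a constant number of blocks and let the answers form the Hadamard encoding of each block. The Bernstein--Vazirani algorithm~\cite{BV97} then recovers a block at the price of one instance. Hadamard-coded addresses were used for other purposes in~\cite{AdW14,CCMP20}. The encoding raises the number of instances to a small power of $N$, and we give a direct classical lower bound that can afford this.

Third, we transfer the separation to other gadgets. Each input to $\varphi^\oplus$ is represented by the position of a single zero in an exponentially long string. With the AND gadget, some player always knows that position, and any separation can be transferred. With a gadget such as equality, neither player need know it, and they can cheaply obtain only additive shares of it. This is why Theorem~\ref{thm:class} requires a separation by an XOR function.

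\section{Preliminaries}

Logarithms are to base $2$. We identify $\zo^n$ with $\mathbb F_2^n$, and $\langle a,b\rangle$ is the inner product over $\mathbb F_2$. The players hold \emph{shares} of $z$ if Alice has $x$, Bob has $y$, and $x\oplus y=z$. From shares of $z$ they obtain shares of any $\mathbb F_2$-linear function of $z$ without communicating. The \emph{distance} between two distributions is their total variation distance. Constants hidden by asymptotic notation may depend on $\epsilon$ and on the gadget.

\subsection{Communication Complexity}

We use the following standard facts~\cite{KN97}. The inputs on which a deterministic protocol produces a given transcript form a rectangle. We assume that the transcript includes the output. Equality of $n$-bit strings can be tested with $O(\log n)$ bits and private coins, so that equal strings are always accepted and unequal strings are accepted with at most a prescribed constant probability. With public coins, $O(\log(1/\eta))$ bits suffice for error $\eta$. Prior entanglement can supply public coins.

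\subsection{Gadgets and AND Functions}

Call $g\colon X\times Y\to\zo$ an \emph{equality gadget} if there are maps $\alpha\colon X\to\Sigma$ and $\beta\colon Y\to\Sigma$ into a finite set such that $g(x,y)=1$ exactly when $\alpha(x)=\beta(y)$.

\begin{theorem}[Sherstov {\cite[\S7]{She10}}]\label{thm:she}
Let $g$ be a fixed gadget. If $g$ contains both $\AND$ and $\OR$, then $R(f\circ g)\le(Q^*(f\circ g)+2)^{O(1)}$ for every total $f$. If $g$ does not contain $\OR$, then $g$ is an equality gadget.
\end{theorem}

The second statement appears in~\cite{She10} as a decomposition of the matrix into all-one blocks. To obtain our form, give each block its own label, give the zero rows one further label, and give the zero columns another.

An \emph{AND decision tree} may query the conjunction of any set of variables. Let $\mathrm{mon}(f)$ be the number of monomials in the real multilinear polynomial for $f$, and let $D$ denote deterministic communication complexity.

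\begin{theorem}\label{thm:andknown}
Let $f\colon\zo^n\to\zo$ be total and nonconstant, $n\ge2$.
\begin{enumerate}
\item[(a)] \textup{\cite{BBCDL26}} $D(f\circ\AND)=O\bigl((Q^*(f\circ\AND)+1)^7\log^2n\bigr)$.
\item[(b)] \textup{\cite{BdW01}} The matrix of $f\circ\AND$ has rank $\mathrm{mon}(f)$. Hence $\log\mathrm{mon}(f)\le D(f\circ\AND)$.
\item[(c)] \textup{\cite{KLMY21}} $f$ has an AND decision tree of depth $O\bigl((\log\mathrm{mon}(f)+1)^5\log n\bigr)$.
\end{enumerate}
\end{theorem}

\subsection{Forrelation and Lifting}

Fix $k\ge2$ and put $\delta=2^{-5k}$. Let $n$ be a power of $2$, let $H$ be the orthogonal Walsh--Hadamard matrix of order $n$, and let $\mathbf u$ be the unit vector with all entries $n^{-1/2}$. A string $v\in\{-1,1\}^{kn}$ lists the entries of $k$ diagonal matrices $V_1,\dots,V_k$. Put
\[
\Phi(v)=\mathbf u^{\mathsf T}V_kHV_{k-1}H\cdots HV_1\mathbf u .
\]
The partial function $\Forr_k$ equals $1$ if $\Phi(v)\ge\delta$ and $0$ if $|\Phi(v)|\le\delta/2$. We write $R^{\mathrm{dt}}$ for bounded-error randomized query complexity.

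\begin{theorem}[Bansal and Sinha \cite{BS21}]\label{thm:bs}
For fixed $k\ge 2$, one has $R^{\mathrm{dt}}(\Forr_k)=\Omega\bigl((n/\log n)^{1-1/k}\bigr)$.
\end{theorem}

\begin{theorem}[Chattopadhyay et al.\ \cite{CFKMP21}]\label{thm:lift}
There is a constant $c$ with the following property. If $f$ is a partial Boolean function on $n$ variables and $\IP_b$ is the inner product gadget on $b\ge c\log n$ bits, then $R(f\circ\IP_b)=\Omega\bigl(b\,(R^{\mathrm{dt}}(f)-O(1))\bigr)$.
\end{theorem}

\subsection{Linear Extractors}

Let $E\colon\zo^M\to\zo^{K}$ be linear. A nonempty set $A\subseteq\zo^M$ is \emph{good for $E$} if, for $u$ uniform in $A$, the distribution of $E(u)$ is within distance $1/10$ of uniform. If some set is good for $E$, then $E$ is onto, because a proper subspace contains at most half of all points.

\begin{theorem}[Trevisan \cite{Tre01}; Raz, Reingold and Vadhan \cite{RRV02}]\label{thm:ext}
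Fix $\theta>0$. For all large $M$ and all $K\le M^{1-\theta}$, there are $\mathbb F_2$-linear maps $E_\ell\colon\zo^M\to\zo^K$, indexed by seeds $\ell\in\zo^d$ with $d=O(\log M)$, such that every set of size at least $2^{M/2}$ is good for $E_\ell$ for at least a $9/10$ fraction of the seeds.
\end{theorem}

This is their strong extractor for min-entropy $M/2$ and error $1/100$, combined with Markov's inequality. It is linear for each seed because every output bit is a coordinate of a linear encoding of the input. The seed may be lengthened by bits that are ignored.

\section{Combinatorial Ingredients}

We begin with the certificates. The construction is a fully linear proof of Boneh et al.~\cite{BBCGI19}, and we include the argument in the form that we need.

\begin{lemma}\label{lem:cert}
Let $\mathcal C$ be a circuit of AND, XOR and constant gates, with $s\ge2$ inputs and gates in total. Let $K\ge c\,s\log s$, for a suitable absolute constant $c$. There is a map $\cert$ from inputs of $\mathcal C$ to $\zo^K$ with the following property. Given shares of $z$, shares of $\pi\in\zo^K$, and a string $o$ known to both, the players can test the statement
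\[
\pi=\cert(z)\quad\text{and}\quad \mathcal C(z)=o
\]
using private coins, $O(1)$ messages and $O(\log K)$ bits. They always accept a true statement, and they accept a false one with probability at most $1/3$.
\end{lemma}

\begin{proof}
Number the AND gates $1,\dots,t$; we may assume that $t\ge1$. Let $\mathbb K$ be a field of characteristic $2$ with $6s\le|\mathbb K|<12s$, and fix distinct $a_1,\dots,a_t\in\mathbb K$. We read $\pi$ as a claimed value for every gate, followed by the coefficients of a polynomial $P\in\mathbb K[\lambda]$ of degree at most $2t-2$, followed by padding. The claimed values of the input wires are the bits of $z$. Let $A$ and $B$ be the polynomials of degree less than $t$ for which $A(a_j)$ and $B(a_j)$ are the claimed values of the two inputs to the $j$th AND gate. Consider two conditions.
\begin{enumerate}
\item[(1)] The claimed values are consistent at every XOR gate and constant gate, the claimed value of the $j$th AND gate is $P(a_j)$ for every $j$, the claimed output is $o$, and the padding is zero.
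\item[(2)] $P=AB$.
\end{enumerate}
Let $\cert(z)$ consist of the true gate values, the corresponding product $AB$, and zero padding. If the statement is true, both conditions hold. Conversely, the two conditions make the claimed values consistent at every gate. By induction along the circuit they are the true values, and the statement follows.

Condition~(1) is a system $\Lambda(z,\pi)=\kappa$ of $O(K)$ equations, with $\Lambda$ linear over $\mathbb F_2$ and $\kappa$ known to both players. It is checked by one equality test on their shares of $\Lambda(z,\pi)\oplus\kappa$. For~(2), Alice picks $\lambda\in\mathbb K$ at random. The values $A(\lambda),B(\lambda),P(\lambda)$ are $\mathbb F_2$-linear in $(z,\pi)$. She sends $\lambda$ with her shares of them, and Bob checks that $P(\lambda)=A(\lambda)B(\lambda)$. If $P\ne AB$, this check passes with probability less than $2t/|\mathbb K|\le1/3$.
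\end{proof}

The next lemma says that a rectangle with good sides contains nearly its fair share of the pairs that encode any given certificate.

\begin{lemma}\label{lem:rect}
Let $A,B\subseteq\zo^M$ be good for a linear map $E\colon\zo^M\to\zo^K$. Then for every $\pi\in\zo^K$,
\[
\bigl|\{(u,v)\in A\times B: E(u\oplus v)=\pi\}\bigr|\ \ge\ \tfrac45\,2^{-K}|A|\,|B|.
\]
\end{lemma}

\begin{proof}
Let $p$ and $q$ be the distributions of $E(u)$ and $E(v)$ for uniform $u\in A$ and $v\in B$. Write $\min\{p(r),2^{-K}\}=2^{-K}(1-a_r)$ and $\min\{q(r),2^{-K}\}=2^{-K}(1-b_r)$, where $a_r,b_r\in[0,1]$. The average of $a_r$ over $r$ is the distance from $p$ to uniform, so it is at most $1/10$. The same holds for $b_r$. Therefore
\[
\sum_r p(r)\,q(r\oplus\pi)\ \ge\ 2^{-2K}\sum_r(1-a_r-b_{r\oplus\pi})\ \ge\ \tfrac45\,2^{-K}. \qedhere
\]
\end{proof}

Last, we record a standard consequence of the minimax theorem. Given distributions $\mu_0,\mu_1$ and a string $\sigma\in\zo^m$, write $\mu_\sigma=\mu_{\sigma_1}\times\dots\times\mu_{\sigma_m}$.

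\begin{lemma}\label{lem:hard}
There is an absolute constant $c$ with the following property. Let $G$ be a partial communication problem with $R(G)\ge c\,m^2C$, where $m,C\ge1$. Then there are distributions $\mu_0$ on $G^{-1}(0)$ and $\mu_1$ on $G^{-1}(1)$ such that, for all $\sigma,\sigma'\in\zo^m$, every public-coin protocol of cost at most $C$ accepts $\mu_\sigma$ and $\mu_{\sigma'}$ with probabilities that differ by at most $1/4$.
\end{lemma}

\begin{proof}
Put $\eta=1/(4m)$. Suppose that every pair $\mu_0,\mu_1$ is distinguished with advantage more than $\eta$ by some protocol of cost at most $C$. By the minimax theorem, there is a single public-coin protocol of cost at most $C$ whose acceptance probability on every $1$-input exceeds that on every $0$-input by at least $\eta$. Repeating it $O(1/\eta^2)$ times and applying a threshold computes $G$. For large $c$ this contradicts the hypothesis. Hence some pair $\mu_0,\mu_1$ admits advantage at most $\eta$.

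Now change $\sigma$ into $\sigma'$ one coordinate at a time. The other coordinates can be sampled with public coins, so each change alters the acceptance probability by at most $\eta$.
\end{proof}

\section{Quantum Ingredients}

In this section we prepare the hard partial function and show how its answers can encode an address that is cheap to find.

\begin{lemma}\label{lem:base}
Fix $\gamma>0$. For an infinite sequence of integers $L$ with bounded consecutive ratios, there is a partial function $h$ on $\zo^L$ with the following properties.
\begin{enumerate}
\item[(a)] $R(h^\oplus)\ge L^{1-\gamma}$.
\item[(b)] A circuit of size $O(L\log L)$ decides whether $h(t)$ is $0$, $1$ or undefined.
\item[(c)] Fix $\eta>0$. Suppose that the players hold shares of at most $L$ strings $t_s$ in the domain of $h$. Using $O(1)$ messages of $O(\log L)$ qubits and no entanglement, they can map any state $\sum_s\alpha_s\ket s\ket0$ held by Alice to a state within Euclidean distance $\eta$ of $\sum_s(-1)^{h(t_s)}\alpha_s\ket s\ket0$.
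\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k\ge2$ with $1/k<\gamma$. Let $n$ be a large power of $2$, let $b=\lceil c\log(kn)\rceil$ with $c$ as in Theorem~\ref{thm:lift}, and put $L=2bkn$. View $t\in\zo^L$ as a list of $kn$ pairs $(a_i,a_i')$ of $b$-bit strings, and define
\[
h(t)=\Forr_k(v),\qquad v_i=(-1)^{\langle a_i,a'_i\rangle}.
\]

(a) Restrict Alice's share to be zero on every $a_i'$, and Bob's share to be zero on every $a_i$. The resulting problem is $\Forr_k\circ\IP_b$. Theorems~\ref{thm:bs} and~\ref{thm:lift} give $R(h^\oplus)=\Omega((n/\log n)^{1-1/k})$. This exceeds $L^{1-\gamma}$ for large $n$.

(b) The inner products need $O(L)$ gates. The integer $n^{(k+1)/2}\Phi(v)$ is computed by $k-1$ fast Walsh--Hadamard transforms on integers of $O(\log n)$ bits, using $O(n\log^2n)$ gates. It is then compared with fixed thresholds.

(c) The Hadamard test for $\Phi(v)$ makes $k$ controlled phase queries to $v$ and accepts with probability $(1+\Phi(v))/2$. This is at least $1/2+\delta/2$ if $h(t)=1$, and at most $1/2+\delta/4$ if $h(t)=0$. A constant number of repetitions therefore gives a unitary circuit that computes $h(t)$ with error probability at most $\eta^2/4$. Run this circuit, apply a phase $-1$ if its answer is $1$, and run it backward. The result is within distance $\eta$ of $(-1)^{h(t)}\ket0$.

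Alice performs this computation with $s$ as a control. The errors for different $s$ are orthogonal, so the bound $\eta$ also holds for superpositions. Queries are implemented as in~\cite{BCW98}. Alice appends to $\ket{s,i}$ her share of the $i$th pair of $t_s$ and sends these registers, with the control qubit, to Bob. He applies the required phase using his own share and returns the registers. She then erases her share. Each query costs $O(\log L)$ qubits, and there are $O(1)$ queries.
\end{proof}

Fix $h$ as above, with $\gamma\le1/6$. Let $e=\lceil\gamma\log L\rceil$, let $T$ be a positive integer bounded independently of $L$, and put $m=T2^e=O(L^\gamma)$. A string $\ell=(\ell_1,\dots,\ell_T)\in(\zo^e)^T$ has the encoding $\sigma(\ell)\in\zo^m$ given by
\[
\sigma(\ell)_{j,s}=\langle\ell_j,s\rangle,\qquad j\in\{1,\dots,T\},\quad s\in\zo^e.
\]
View $z\in\zo^{mL}$ as a list of $m$ strings $t_{j,s}\in\zo^L$. We say that $z$ \emph{has address} $\ell$ if every $t_{j,s}$ is in the domain of $h$ and $h(t_{j,s})=\sigma(\ell)_{j,s}$. The encoding is injective, so a string has at most one address.

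\begin{lemma}\label{lem:address}
There is a quantum protocol without entanglement, with $O(1)$ messages and cost $O(\log L)$, in which the players hold shares of $z$ and both learn a string in $(\zo^e)^T$. If $z$ has an address, this string equals it with probability at least $2/3$.
\end{lemma}

\begin{proof}
For each $j$, Alice prepares the uniform superposition over $s\in\zo^e$. The players apply Lemma~\ref{lem:base}(c) to the strings $t_{j,s}$, with $\eta^2=1/(3T)$. Suppose that $z$ has address $\ell$. Then the result is within distance $\eta$ of
\[
2^{-e/2}\sum_s(-1)^{\langle\ell_j,s\rangle}\ket s\ket 0 .
\]
Measuring in the Hadamard basis gives $\ell_j$ except with probability at most $\eta^2$. Alice sends the $T$ outcomes to Bob. If $z$ has no address, the same steps produce some string at the same cost.
\end{proof}

\section{Quantum-Classical Separation}

We now construct the function of Theorem~\ref{thm:xor}. Assume that $\epsilon\le1$ and put $\gamma=\epsilon/6$. Take $L$ large, let $h$ be given by Lemma~\ref{lem:base}, and put
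\[
K=\lceil L^{1+2\gamma}\rceil,\qquad M=\lceil L^{1+3\gamma}\rceil .
\]
Then $K\le M^{1-\gamma/3}$, so Theorem~\ref{thm:ext} provides linear maps $E_\ell\colon\zo^M\to\zo^K$ with seed length $d=O(\log L)$. Let $T=\lceil d/e\rceil$, which is bounded, and lengthen the seed to $Te$ bits. Seeds and addresses are now the same objects.

By Lemma~\ref{lem:base}(b), there is a circuit $\mathcal C$ of size $O(mL\log L)$ that outputs $(1,\ell)$ if $z$ has address $\ell$, and outputs the zero string if $z$ has no address. It reads a candidate $\ell$ from the answers at unit vectors $s$ and checks all $m$ answers against $\sigma(\ell)$. Since $mL\log^2L=o(K)$, Lemma~\ref{lem:cert} supplies a map $\cert\colon\zo^{mL}\to\zo^K$ for this circuit. For $z\in\zo^{mL}$ and $w\in\zo^M$, define
\begin{equation}\label{eq:phi}
\varphi(z,w)=
\begin{cases}
1&\text{if $z$ has an address $\ell$ and $E_\ell(w)=\cert(z)$,}\\
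0&\text{otherwise.}
\end{cases}
\end{equation}
This is a total function of $N=mL+M=\Theta(L^{1+3\gamma})$ variables. We write $(x,u)$ for Alice's input to $\varphi^\oplus$ and $(y,v)$ for Bob's, so that $z=x\oplus y$ and $w=u\oplus v$.

\begin{theorem}[Quantum upper bound]\label{thm:upper}
$Q(\varphi^\oplus)=O(\log L)$, using $O(1)$ messages.
\end{theorem}

\begin{proof}
The players obtain a string $\ell$ by Lemma~\ref{lem:address}. By linearity, $E_\ell(u)$ and $E_\ell(v)$ are shares of $E_\ell(w)$. They use Lemma~\ref{lem:cert} to test whether $E_\ell(w)=\cert(z)$ and $\mathcal C(z)=(1,\ell)$, and they output the result.

If $\varphi(z,w)=1$, then $\ell$ is the address of $z$ with probability at least $2/3$, and in that case the test accepts. If $\varphi(z,w)=0$, the tested statement is false for every $\ell$. The test then accepts with probability at most $1/3$.
\end{proof}

For the lower bound, we show that a correct classical protocol must usually make one side of its final rectangle bad for the map $E_\ell$ at the true address. A large set is bad for few seeds, so the protocol must have learned something about the address.

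\begin{theorem}[Classical lower bound]\label{thm:lower}
$R(\varphi^\oplus)=\Omega(L^{1-3\gamma})$.
\end{theorem}

\begin{proof}
Let $\Pi$ be a public-coin protocol for $\varphi^\oplus$ with error at most $1/10$ and cost $C=O(R(\varphi^\oplus))$. If $C>M/4$, we are done. If $R(h^\oplus)<c\,m^2(C+2)$, where $c$ is the constant of Lemma~\ref{lem:hard}, we are also done, since $R(h^\oplus)\ge L^{1-\gamma}$ and $m=O(L^\gamma)$. Assume that neither holds. Let $\mu_0,\mu_1$ be the distributions that Lemma~\ref{lem:hard} provides for $h^\oplus$ and cost $C+2$. We will reach a contradiction.

Once the coins of $\Pi$ are fixed, each transcript $\tau$ has a rectangle $A_\tau\times B_\tau$. Put
\[
A_{\tau,x}=\{u:(x,u)\in A_\tau\},\qquad B_{\tau,y}=\{v:(y,v)\in B_\tau\}.
\]
Alice can compute the first set and Bob the second. For each seed $\ell$, define a protocol $\Pi_\ell$ on inputs $x,y\in\zo^{mL}$ as follows. The players draw independent uniform $u,v\in\zo^M$ and run $\Pi$, obtaining $\tau$. Alice announces whether $A_{\tau,x}$ is good for $E_\ell$, and Bob announces whether $B_{\tau,y}$ is. They accept if at least one of the two sets is not good. The cost of $\Pi_\ell$ is at most $C+2$.

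\medskip\noindent
\emph{Step 1: if $x\oplus y$ has address $\ell$, then $\Pi_\ell$ accepts with probability at least $3/4$.}
If $E_\ell$ is not onto, no set is good and $\Pi_\ell$ always accepts. So assume that $E_\ell$ is onto, and put $\pi=\cert(x\oplus y)$. Let $\Pr_0$ refer to a run of $\Pi$ with $(u,v)$ uniform. Let $\Pr_1$ refer to a run with $(u,v)$ uniform among the $2^{2M-K}$ pairs that satisfy $E_\ell(u\oplus v)=\pi$. By~\eqref{eq:phi}, these are exactly the pairs on which $\varphi^\oplus$ equals $1$. Hence
\[
\Pr\nolimits_0[\Pi\text{ accepts}]\le\tfrac1{10}+2^{-K},\qquad \Pr\nolimits_1[\Pi\text{ rejects}]\le\tfrac1{10}.
\]
Fix the coins of $\Pi$ and a transcript $\tau$ for which both sets are good. The transcript is $\tau$ exactly when $(u,v)\in A_{\tau,x}\times B_{\tau,y}$. By Lemma~\ref{lem:rect},
\[
\Pr\nolimits_1[\tau]\ \ge\ \frac{\frac45\,2^{-K}|A_{\tau,x}|\,|B_{\tau,y}|}{2^{2M-K}}\ =\ \tfrac45\Pr\nolimits_0[\tau].
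\]
Sum over the rejecting transcripts of this kind and average over the coins. This gives
\[
\Pr\nolimits_0[\Pi\text{ rejects and both sets are good}]\le\tfrac54\cdot\tfrac1{10}=\tfrac18 .
\]
Therefore both sets are good with probability at most $\frac18+\frac1{10}+2^{-K}\le\frac14$.

\medskip\noindent
\emph{Step 2: for every $x,y$, the acceptance probability of $\Pi_\ell$, averaged over uniform $\ell$, is at most $1/4$.}
Fix the coins of $\Pi$ and fix $v$. The transcript then partitions the $2^M$ choices of $u$ into at most $2^C$ classes, and each class is a set $A_{\tau,x}$. Consequently
\[
\Pr\bigl[\,|A_{\tau,x}|<2^{M/2}\bigr]\le 2^{C-M/2}\le2^{-M/4}.
\]
The same bound holds for $B_{\tau,y}$. The run of $\Pi$ does not depend on $\ell$. By Theorem~\ref{thm:ext}, a set of size at least $2^{M/2}$ fails to be good for at most a $1/10$ fraction of the seeds. So the average acceptance probability is at most $2(\frac1{10}+2^{-M/4})\le\frac14$.

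\medskip
By Step~2, there is a seed $\ell$ such that $\Pi_\ell$ accepts $\mu_{0^m}$ with probability at most $1/4$. For every $(x,y)$ in the support of $\mu_{\sigma(\ell)}$, the string $x\oplus y$ has address $\ell$. By Step~1, $\Pi_\ell$ accepts $\mu_{\sigma(\ell)}$ with probability at least $3/4$. The two probabilities differ by at least $1/2$, contrary to Lemma~\ref{lem:hard}.
\end{proof}

Since $(1-3\gamma)/(1+3\gamma)\ge1-6\gamma=1-\epsilon$, Theorems~\ref{thm:upper} and~\ref{thm:lower} prove Theorem~\ref{thm:xor} for a sequence of lengths $N$ with bounded consecutive ratios. Adding dummy variables covers all other lengths.

\section{Masked Problems}

We next encode a communication problem in the second-highest nontrivial level of the Boolean cube. Let $G\colon P\times P'\to\zo$ be total, where $P$ and $P'$ are regarded as disjoint. Define a function $f_G$ with one variable for each element of $P\cup P'$:
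\[
f_G(z)=
\begin{cases}
1&\text{if $z$ has at most one zero,}\\
G(p,q)&\text{if the zeroes of $z$ are exactly one $p\in P$ and one $q\in P'$,}\\
0&\text{otherwise.}
\end{cases}
\]
An accepted input has at most two zeroes, and changing one of them to $1$ leaves at most one. Hence $f_G$ is monotone.

\begin{lemma}\label{lem:embed}
If $g$ is a nontrivial equality gadget, then $G$ is a submatrix of $f_G\circ g$.
\end{lemma}

\begin{proof}
Let $\alpha,\beta$ be the labelings of $g$. Choose $x^1,y^1$ with $g(x^1,y^1)=1$. If $\alpha$ were constant, $g$ would depend only on its second argument. So some $x^0$ has $\alpha(x^0)\ne\alpha(x^1)$, and hence $g(x^0,y^1)=0$. Similarly, some $y^0$ has $g(x^1,y^0)=0$.

Given $p\in P$, Alice puts $x^0$ in coordinate $p$ and $x^1$ in all other coordinates. Given $q\in P'$, Bob puts $y^0$ in coordinate $q$ and $y^1$ in all others. The gadget outputs are zero exactly at $p$ and $q$, so $f_G\circ g$ takes the value $G(p,q)$.
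\end{proof}

For the AND gadget, this encoding loses nothing.

\begin{theorem}\label{thm:universal}
For every total $G\colon\zo^N\times\zo^N\to\zo$,
\[
R(f_G\circ\AND)\ge R(G),\quad Q^*(f_G\circ\AND)=O(Q^*(G)+1),\quad Q(f_G\circ\AND)=O(Q(G)+\log N+1).
\]
\end{theorem}

\begin{proof}
AND is a nontrivial equality gadget, so the first bound follows from Lemma~\ref{lem:embed}.

For the other two, let $S$ and $S'$ be the sets of zeroes of Alice's and Bob's inputs. The zeroes of $x\wedge y$ form the set $S\cup S'$. Each player announces whether his or her set meets $P$ in zero, one or more elements. If both sets meet $P$ in one element, they test whether these two elements are equal. They do the same for $P'$. With small constant error, this costs $O(1)$ bits with public coins and $O(\log N+1)$ bits without them.

The players now know the answer, unless $S\cup S'=\{p,q\}$ with $p\in P$ and $q\in P'$. In that case they also know who holds $p$ and who holds $q$. If one player holds both, that player announces $G(p,q)$. Otherwise they run a protocol for $G$ with error $1/10$, with the holder of $p$ in Alice's role.
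\end{proof}

Take $G=\varphi^\oplus$ from Theorem~\ref{thm:xor}. Then $f_G$ has $n=2^{N+1}$ variables, and Theorem~\ref{thm:universal} gives Theorem~\ref{thm:and}. Other values of $n$ are handled with dummy variables.

\begin{remark}
Theorem~\ref{thm:universal} shows that the conjecture for $f(x\wedge y)$ was equivalent to the conjecture for all total functions. Combined with~\cite{Gav26}, it already gives a superpolynomial gap for AND functions. Theorem~\ref{thm:xor} makes that gap $2^{\Omega(Q)}$.
\end{remark}

For a general equality gadget, the players need not know where the zeroes are. The XOR structure of $\varphi^\oplus$ lets them do without this knowledge.

\begin{theorem}\label{thm:eq}
Let $g$ be a fixed equality gadget, and let $G=\psi^\oplus$ for a total function $\psi\colon\zo^N\to\zo$. Then
\[
Q^*(f_G\circ g)=O(Q^*(G)+1).
\]
\end{theorem}

\begin{proof}
Here $P$ and $P'$ are copies of $\zo^N$. Replace each input coordinate by its label in $\Sigma$. The zeroes among the gadget outputs are then the \emph{mismatches}, the coordinates where Alice's and Bob's labels differ.

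The players first determine whether $P$ contains zero, one or more mismatches, by the usual hashing protocol for Hamming distance~\cite{Yao03}. Using public coins, they assign each coordinate of $P$ to one of $100$ buckets at random. They test their labels for equality on each bucket, with one-sided error $10^{-4}$, and count the buckets found unequal. If there is at most one mismatch, the count is correct except with probability $10^{-4}$. If there are at least two, the count is at least two except with probability $1/100+2\cdot10^{-4}$. They do the same for $P'$. This costs $O(1)$ bits and determines the value of $f_G\circ g$, unless there is exactly one mismatch $p\in P$ and exactly one mismatch $q\in P'$.

In the remaining case, they exchange, for each label in $\Sigma$, the parity of its number of occurrences in $P$. Their parities differ for exactly two labels, namely the two that appear at $p$. Let $\lambda$ be the first of these. Each player computes the XOR of all indices $i\in P=\zo^N$ at which he or she has the label $\lambda$. The two index sets differ only in $p$, so the two results are shares of $p$. They obtain shares of $q$ in the same way, at a total cost of $O(|\Sigma|)$ bits.

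Adding these gives shares of $p\oplus q$. The players run a protocol for $\psi^\oplus$ with error $1/10$ on these shares and learn $\psi(p\oplus q)=G(p,q)$. The total error is less than $1/3$.
\end{proof}

\section{Results for Composed Functions}

We can now classify all gadgets.

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Part~(i) is contained in Theorem~\ref{thm:she}.

For part~(ii), note that replacing $g$ by $\neg g$ and $f(z)$ by $\neg f(\neg z)$ negates $f\circ g$, preserves monotonicity, and exchanges the roles of AND and OR. We may therefore assume that $g$ contains $\AND$ but not $\OR$. By Theorem~\ref{thm:she}, $g$ is an equality gadget.

Let $G=\varphi^\oplus$ be given by Theorem~\ref{thm:xor}. The monotone function $f_G$ has $n=2^{N+1}$ variables. Lemma~\ref{lem:embed} and Theorem~\ref{thm:eq} give
\[
R(f_G\circ g)=\Omega(N^{1-\epsilon})=\Omega(\log^{1-\epsilon}n),\qquad Q^*(f_G\circ g)=O(\log N)=O(\log\log n).
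\]
Other values of $n$ are again handled with dummy variables.

For the upper bound in~(ii), let $f$ be any nonconstant function. Since $f\circ\AND$ is a submatrix of $f\circ g$, we have $Q^*(f\circ\AND)\le Q^*(f\circ g)$. The three parts of Theorem~\ref{thm:andknown} then give an AND decision tree for $f$ of depth
\[
\Delta\le(Q^*(f\circ g)+\log n)^{O(1)}.
\]
A query to $\bigwedge_{i\in I}g(x_i,y_i)$ asks whether the strings $(\alpha(x_i))_{i\in I}$ and $(\beta(y_i))_{i\in I}$ are equal. Answering each query with error $1/(3\Delta)$ yields $R(f\circ g)=O(\Delta\log(2\Delta))$.

For part~(iii), every $2\times2$ submatrix of $g$ has an even number of ones. Fixing a row $x_0$ and a column $y_0$, we obtain
\[
g(x,y)=a(x)\oplus b(y),\qquad\text{where}\quad a(x)=g(x,y_0),\quad b(y)=g(x_0,y)\oplus g(x_0,y_0).
\]
Both $a$ and $b$ are nonconstant because $g$ is nontrivial. Hence the matrix of $f\circ g$ is that of $f^\oplus$ with some rows and columns repeated, and Theorem~\ref{thm:xor} applies.
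\end{proof}

\begin{remark}
Our protocols rely on equality tests, which require error. The results therefore say nothing about quantum-classical equivalence in the exact model, or about the log-rank conjecture. We also leave open the best exponent of $\log n$ in a bound $R(f\circ\AND)\le (Q^*(f\circ\AND)+2)^{O(1)}\log^{c}n$. By Theorem~\ref{thm:and} and~\cite{BBCDL26}, it lies between $1$ and $2$.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{ABK16} S.~Aaronson, S.~Ben-David, and R.~Kothari. Separations in query complexity using cheat sheets. In \emph{STOC}, 2016.

\bibitem{AdW14} A.~Ambainis and R.~de~Wolf. How low can approximate degree and quantum query complexity be for total Boolean functions? \emph{Comput. Complexity}, 23(2), 2014.

\bibitem{ABB16} A.~Anshu, A.~Belovs, S.~Ben-David, M.~G\"o\"os, R.~Jain, R.~Kothari, T.~Lee, and M.~Santha. Separations in communication complexity using cheat sheets and information complexity. In \emph{FOCS}, 2016.

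\bibitem{BS21} N.~Bansal and M.~Sinha. $k$-Forrelation optimally separates quantum and classical query complexity. In \emph{STOC}, 2021.

\bibitem{BV97} E.~Bernstein and U.~Vazirani. Quantum complexity theory. \emph{SIAM J. Comput.}, 26(5), 1997.

\bibitem{BBCDL26} S.~K.~Bhattacharya, F.~Byramji, A.~Chattopadhyay, Y.~Dahiya, and S.~Lovett. Quantum-classical equivalence for AND-functions. arXiv:2606.03249, 2026.

\bibitem{BBCGI19} D.~Boneh, E.~Boyle, H.~Corrigan-Gibbs, N.~Gilboa, and Y.~Ishai. Zero-knowledge proofs on secret-shared data via fully linear PCPs. In \emph{CRYPTO}, 2019.

\bibitem{BCW98} H.~Buhrman, R.~Cleve, and A.~Wigderson. Quantum vs.\ classical communication and computation. In \emph{STOC}, 1998.

\bibitem{BdW01} H.~Buhrman and R.~de~Wolf. Communication complexity lower bounds by polynomials. In \emph{CCC}, 2001.

\bibitem{CCMP20} S.~Chakraborty, A.~Chattopadhyay, N.~S.~Mande, and M.~Paraashar. Quantum query-to-communication simulation needs a logarithmic overhead. In \emph{CCC}, 2020.

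\bibitem{CDL26} A.~Chattopadhyay, Y.~Dahiya, and S.~Lovett. Restriction trees for sparsity and applications. 2025.

\bibitem{CFKMP21} A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir, and T.~Pitassi. Query-to-communication lifting using low-discrepancy gadgets. \emph{SIAM J. Comput.}, 50(1), 2021.

\bibitem{Gav26} D.~Gavinsky. On the quantum communication complexity of total functions. arXiv:2608.18784, 2026.

\bibitem{KLMY21} A.~Knop, S.~Lovett, S.~McGuire, and W.~Yuan. Log-rank and lifting for AND-functions. In \emph{STOC}, 2021.

\bibitem{KN97} E.~Kushilevitz and N.~Nisan. \emph{Communication Complexity}. Cambridge University Press, 1997.

\bibitem{LG26} F.~Le~Gall. Improved separations between quantum and classical communication complexity of total functions. arXiv:2609.16726, 2026.

\bibitem{MO09} A.~Montanaro and T.~Osborne. On the communication complexity of XOR functions. arXiv:0909.3392, 2009.

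\bibitem{RRV02} R.~Raz, O.~Reingold, and S.~Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. \emph{J. Comput. Syst. Sci.}, 65(1), 2002.

\bibitem{Raz03} A.~A.~Razborov. Quantum communication complexity of symmetric predicates. \emph{Izv. Math.}, 67(1), 2003.

\bibitem{She10} A.~A.~Sherstov. On quantum-classical equivalence for composed communication problems. \emph{Quantum Inf. Comput.}, 10(5--6), 2010.

\bibitem{SSW21} A.~A.~Sherstov, A.~A.~Storozhenko, and P.~Wu. An optimal separation of randomized and quantum query complexity. In \emph{STOC}, 2021.

\bibitem{SZ08} Y.~Shi and Y.~Zhu. Tensor norms and the classical communication complexity of nonlocal quantum measurement. \emph{SIAM J. Comput.}, 38(3), 2008.

\bibitem{SZ09} Y.~Shi and Y.~Zhu. Quantum communication complexity of block-composed functions. \emph{Quantum Inf. Comput.}, 9(5--6), 2009.

\bibitem{Tre01} L.~Trevisan. Extractors and pseudorandom generators. \emph{J. ACM}, 48(4), 2001.

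\bibitem{Yao03} A.~C.-C.~Yao. On the power of quantum fingerprinting. In \emph{STOC}, 2003.

\bibitem{ZS09} Z.~Zhang and Y.~Shi. Communication complexities of symmetric XOR functions. \emph{Quantum Inf. Comput.}, 9(3--4), 2009.

\end{thebibliography}
\end{document}
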